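\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{covlem}{Covering Lemma}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\sm}{\smallsetminus}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inj}{\operatorname{inj}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

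\title[Relatively compact rotation domains]{A priori bounds for relatively compact\\ rotation domains: {\small the Diophantine case.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Siegel disk or a Herman ring is relatively compact if the map is holomorphic near its closure. For Diophantine rotation numbers we prove {\it a priori} bounds for the invariant curves in such a domain, assuming nothing about the map away from it. They imply that every boundary component is a Jordan curve through a critical point. This applies to all bounded Diophantine Siegel disks of entire functions, and it removes the injectivity hypothesis from Herman's theorem of 1985.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f:\mathcal U\to\hC$ be a holomorphic map on an open subset of the sphere. A {\it rotation domain} of $f$ is an invariant domain $\Delta\subset\mathcal U$ on which $f$ is conformally conjugate to an irrational rotation of a disk or of an annulus of finite modulus. A maximal one is a {\it Siegel disk} or a {\it Herman ring}. We call $\Delta$ {\it relatively compact} if $\overline\Delta\subset\mathcal U$. The rotation number $\theta$ is {\it Diophantine} if $|\theta-p/q|\ge cq^{-\tau}$ for some $c,\tau>0$ and all rationals $p/q$.

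Herman \cite{H} proved that the boundary of a relatively compact Diophantine Siegel disk contains a critical point, provided that $f$ is injective on this boundary. It has been an open problem whether the proviso is needed, and whether such a boundary must be a Jordan curve (compare \cite{R}). We settle both questions.

\begin{mainthm}
Let $\Delta$ be a relatively compact rotation domain with Diophantine rotation number. Then every component of $\partial\Delta$ is a Jordan curve. If $\Delta$ is maximal, then each of these curves contains a critical point of $f$.
\end{mainthm}

Passing to an iterate, we obtain:

\begin{cor}
Let $f$ be a transcendental entire or meromorphic function with a bounded cycle of Siegel disks or Herman rings of Diophantine rotation number. Then all boundary components of these domains are Jordan curves, and at least one of them contains a critical point of $f$.
\end{cor}

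The singular set of $f$ may be arbitrary here. The Main Theorem rests on uniform estimates for the invariant curves $\Ga\subset\Delta$. Measure lengths on $\Ga$ in the linearizing coordinate. For an arc $I\subset\Ga$, let $W(I;t)$ be the extremal width of the family of curves in $\hC$ that join $I$ to the part of $\Ga$ at distance at least $t$ from $I$.

\begin{thm}[A priori bounds]\label{bounds}
Under the assumptions of the Main Theorem, there is a constant $C$ with the following properties, uniformly over all invariant curves $\Ga$ close to a given component of $\partial\Delta$.
\begin{itemize}
\item[(i)] $W(I;|I|)\le C\log(1/|I|)$ for all sufficiently short arcs $I$.
\item[(ii)] For every small $t>0$ there is an $\eps>0$ such that $W(I;t)\le C$ whenever $|I|\le\eps$.
\end{itemize}
\end{thm}

\begin{rem}
For general maps, a boundary critical point was known to exist when $\theta$ is of bounded type \cite{GS}, or when the boundary is assumed to be a Jordan curve \cite{G}. Maps with two singular values are studied in \cite{CR,BF}. For transcendental maps, the Jordan property was known in particular families, mostly for bounded type; see \cite{Za,CE,YZZ}. It was also known for rational maps and bounded type \cite{Zh1}, for polynomials when the partial quotients satisfy $\log a_n=O(\sqrt n)$ \cite{PZ,Zh2}, and for quadratic polynomials of high type \cite{SY}. Bounds that are uniform in $\theta$ have been obtained for polynomials in \cite{DL,DLZ}. These Jordan curve theorems and uniform bounds use the global structure of the map, which we do not have.
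\end{rem}

\begin{rem}
Some arithmetic condition is necessary: Ch\'eritat \cite{C} constructed relatively compact Siegel disks bounded by pseudo-circles. Herman's argument works for the optimal class of rotation numbers for which analytic circle diffeomorphisms are linearizable. Our proof does not reach that whole class.
\end{rem}

The strategy comes from the work of Kahn and Lyubich on decorations \cite{KL2}. They show that a very degenerate annulus forces a worse degeneration on another level. To do so they spread it along an orbit, apply the Covering Lemma to each copy, and add up the results by the Quasi-Additivity Law \cite{KL1}. We apply this scheme to the arcs of an invariant curve.

The paper is arranged as follows. In \S\ref{setup} we fix the scales and explain how to pull back along $\Ga$ by a map that is only locally defined. In \S\ref{necks} we study {\it necks}, the wide rectangles outside $\Ga$. In \S\ref{covering} we prove a local form of the Covering Lemma, with quasi-additivity built in. In \S\ref{improving} we consider a scale on which the degeneration is nearly the worst, and show that it cannot be very large. This gives (i). Iterating the Covering Lemma then gives (ii), and the Main Theorem follows in \S\ref{conclusion}. Two estimates on hyperbolic area are kept for the Appendix.

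\begin{rem}
Several other ideas are borrowed. Dudko and Lyubich \cite{DL} and Lim \cite{L} brought the near-degenerate regime to rotation domains, with the degeneration pushed to deeper scales. Lemma \ref{snake} and Case 2 of Lemma \ref{high} are relatives of the snakes and of the logarithmic rule for fjords in \cite{DL}. Lemma \ref{disjoint} is a version of Kahn's canonical foliation \cite{K}, with a linear error as in \cite{KL3}. Case 1 of Lemma \ref{high} is the series law argument of \cite{K,KL2}. Proving the Covering Lemma by hyperbolic area is an idea of Drach \cite{Dr}, who also points to earlier area estimates in the spirit of Lemma \ref{gain}. We prove all the versions that we use.
\end{rem}

\subsection{Terminology and Notation}
We let $\T=\R/\Z$. A {\it test function} is a continuous function $u:\hC\to[0,1]$ of Sobolev class $W^{1,2}$, and $\EE(u)=\int|\nabla u|^2$ is its {\it energy}. The energy of a maximum or a minimum is at most the sum of the energies. The extremal width of the family of curves joining two disjoint continua is the least energy of a test function equal to $1$ on one of them and to $0$ on the other; see \cite{A}.

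Hyperbolic metrics have curvature $-1$. For an open set $S$, the metric $\rho_S$ and the area $\area_S$ are defined componentwise.

Positive constants $C$ and $c$ depend only on $f$, $\Delta$ and the choices made in \S\ref{setup}. {\it They never depend on $\Ga$.} Further dependence is shown by subscripts.

\section{Invariant curves, scales, and pullbacks}\label{setup}

\subsection{Invariant curves and scales}
Fix an end of $\Delta$. Near it, $\Delta$ is parametrized by a conformal embedding $h$ of a cylinder $\T\times(0,2y_*)$, with $\zeta=x+iy$, such that $f(h(\zeta))=h(\zeta+\theta)$ and the end corresponds to $y\to0$. Let $\Ga_*=h(\T+iy_*)$, and let $\Ga=h(\T+iy)$ for some $y\le y_*/2$. We identify $\Ga$ with $\T$.

The closed annulus between $\Ga$ and $\Ga_*$ is the {\it collar}. Distances on $\Ga$ and in the collar are measured in the coordinate $\zeta$. The side of $\Ga$ that contains $\Ga_*$ is called {\it inner}; the other side is a Jordan domain $X$. For an arc $I$, we let $3I$ be the concentric arc that is three times longer.

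Let $p_n/q_n$ be the convergents of $\theta$, and let $\de_n=|q_n\theta-p_n|$. We use the following standard facts.
\begin{itemize}
\item[(S1)] $1/2<q_{n+1}\de_n<1$, and the points $j\theta$, $0\le j<q_{n+1}$, cut $\T$ into arcs of length between $\de_n$ and $2\de_n$.
\item[(S2)] Consequently, any arc of length at most $\de_n$ is moved into any arc of length $3\de_n$ by some rotation $j\theta$ with $0\le j\le1/\de_n$.
\item[(S3)] Since $\theta$ is Diophantine, $\de_{n+1}\ge\de_n^{\kappa}$ for some $\kappa$ and all $n\ge1$.
\end{itemize}
Fix $\de_*=\de_{n_0}\le\min(1,y_*)/100$ with $n_0\ge1$.

\subsection{Widths of arcs}
Put
$$
\om(\eps,t)=1+\sup_{|I|\le\eps}W(I;t),\qquad K(\de)=\om(\de,\de).
$$
Subdividing an arc, we see that
\begin{equation}\label{subdiv}
K(\de)\le\lceil\de/\eps\rceil\,\om(\eps,\de)\le\lceil\de/\eps\rceil\,K(\eps)\qquad(\eps\le\de\le\de_*).
\end{equation}
Since $h$ is conformal on both sides of $\Ga$, the function $K$ is bounded on $(0,\de_*]$, by a bound that depends on $\Ga$.

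Let $u$ be the extremal function for $W(I;t)$, and put $v_{I,t}=\max(2u-1,0)$. Its energy is at most $4W(I;t)$. If $\dist(I,I')\ge2t$, then the sum of the two extremal functions is at most $1$ on $\Ga$ and harmonic off $\Ga$. By the Maximum Principle,
\begin{equation}\label{disj}
\{v_{I,t}>0\}\cap\{v_{I',t}>0\}=\emptyset\qquad\text{if }\dist(I,I')\ge2t.
\end{equation}

A family of domains $V_k$ with base points $z_k\in V_k\cap\Ga$ is called {\it separated} if the $V_k$ are pairwise disjoint, and each $V_k$ misses $\Ga_*$ and the vertical segments joining $z_l$ to $\Ga_*$ for all $l\ne k$.

The {\it filling} of $V_k$ is the complement of the component of $\hC\sm V_k$ that contains $\Ga_*$. It is a simply connected domain. That component contains the segments of all the other members, and hence their domains. It follows that the fillings again form a separated family.

\begin{lem}\label{bump}
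Let $t\le\de_*$, and let $I_k$ be arcs of length at most $t$ at mutual distances at least $4t$. Then there are a separated family of simply connected domains $V_k\supset I_k$, with $z_k\in I_k$, and test functions $b_k$ such that:
\begin{itemize}
\item all points of $V_k\cap\Ga$ are at distance less than $t$ from $I_k$;
\item $b_k=1$ on $I_k$, $b_k=0$ off $V_k$, and $\EE(b_k)\le4W(I_k;t)+C$.
\end{itemize}
\end{lem}

\begin{proof}
Let $N_k$ be the closed $t$-neighborhood of $I_k$ in $\Ga$. Let $\phi_k$ be equal to $1$ on $X$, to $\max(1-\dist(\zeta,N_k)/t,0)$ in the collar, and to $0$ elsewhere. The function $\min(v_{I_k,t},\phi_k)$ is a test function, because $v_{I_k,t}$ vanishes near $\Ga\sm\inter N_k$. Let $b_k$ be its restriction to the component of its positivity set that contains $I_k$, extended by zero. By \eqref{disj} these components form a separated family. Let $V_k$ be their fillings. The arc $\Ga\sm\inter N_k$ is joined to $\Ga_*$ outside the $k$-th component, so it misses $V_k$.
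\end{proof}

\subsection{Pullbacks}
We first extend $f$ topologically. Choose smoothly bounded domains $\overline\Delta\subset\Om\Subset\Om_1\Subset\mathcal U$ and a coordinate such that $\overline\Om_1\subset\mathbb C$ and $f$ has no poles or critical points in $\overline\Om_1\sm\Om$. By Runge's Theorem there is a rational function $Q$ such that $f-Q$ is holomorphic and arbitrarily small near $\overline\Om_1$. Interpolating between $f$ and $Q$ in $\Om_1\sm\Om$, we obtain a quasiregular map $F:\hC\to\hC$ equal to $f$ on $\Om$. It is a branched covering of some degree $d$.

Fix a smooth test function $\chi$ that is equal to $1$ on $\overline\Delta$ and has compact support in $\Om$. (Should $\Delta$ be dense, $f$ would be rational, and we would take $\Om=\hC$, $F=f$, $\chi=1$.)

\begin{lem}[Transport]\label{transport}
Let $(V_k,z_k)$ be a separated family and let $J\ge1$. Let $S_0$ be an open set missing $\Ga_*$, and put $S_{i+1}=\Om\cap f^{-1}(S_i)$. Then there are numbers $c_k\ge0$ (``costs'') with $\sum c_k\le CJ$ and the following property.

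Let $u$ be a test function that vanishes off $V_k$ and equals $1$ on an arc $I\ni z_k$ of $\Ga$, and let $0\le j\le J$. Then there is a test function $\tilde u$ such that $\tilde u=1$ on $I-j\theta$, $\tilde u(x)\le u(x+j\theta)$ on $\Ga$, and
$$
\EE(\tilde u)\le d^{c_k}(\EE(u)+c_k).
$$
If $\{u>0\}\subset S_0$, then moreover $\{\tilde u>0\}\subset S_j$ and
$$
\area_{S_j}\{\tilde u>0\}\le d^{c_k}(\area_{S_0}\{u>0\}+c_k).
$$
\end{lem}

\begin{proof}
Let $V_k^0$ be the filling of $V_k$. Let $Y_k^{i+1}$ be the component of $F^{-1}(V_k^i)$ containing $z_k-(i+1)\theta$, and let $V_k^{i+1}$ be its filling. Since $F$ rotates the collar, the domains $V_k^i$ form a separated family for every $i$. The degree $d_k^i$ of $F:Y_k^{i+1}\to V_k^i$ is at most $d$. It equals $1$ unless $V_k^i$ contains a critical value of $F$.

Let $\gamma_{i+1}$ be the measure $\rho_{S_{i+1}}^2-f^*\rho_{S_i}^2$ restricted to $S_{i+1}\cap\supp\chi$. By Lemma \ref{gain}, it is nonnegative and its mass is at most $C$. Put
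$$
c_k=\#\{i<J:\ d_k^i>1\}+\sum_{1\le i\le J}\Big(\int_{V_k^i}|\nabla\chi|^2+\gamma_i(V_k^i)\Big).
$$
By disjointness, each time $i$ contributes at most $C$ to $\sum c_k$.

Let $u^0=u$. Let $u^{i+1}=\min(\chi,u^i\circ F)$ on $Y_k^{i+1}$, and $u^{i+1}=0$ elsewhere. The map $F$ is holomorphic on the set where $u^{i+1}>0$. Therefore
\begin{gather*}
\EE(u^{i+1})\le d_k^i\,\EE(u^i)+\int_{V_k^{i+1}}|\nabla\chi|^2,\\
\area_{S_{i+1}}\{u^{i+1}>0\}\le d_k^i\area_{S_i}\{u^i>0\}+\gamma_{i+1}(V_k^{i+1}),
\end{gather*}
the latter when $\{u>0\}\subset S_0$. Take $\tilde u=u^j$.
\end{proof}

When no area is involved, we take $S_0=\emptyset$.

\section{Necks}\label{necks}

Let $B$ and $B'$ be disjoint closed arcs of $\Ga$. Their hyperbolic convex hull $R$ in $X$ is the {\it neck} with {\it base} $B$ and {\it roof} $B'$. It is bounded by two geodesics, its {\it sides}. Map $X$ conformally onto the strip $\R\times(0,1)$ so that the common perpendicular of the sides goes into the middle line. The neck becomes $[0,w]\times(0,1)$, with $B$ at the bottom. We call $w=w(B,B')$ the {\it width} of the neck, and the vertical segments its {\it leaves}. They are geodesics, so a vertical subrectangle of a neck is a neck. Let $\nu$ be the horizontal length on $B\cup B'$ in this coordinate.

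The following properties are immediate from the model.
\begin{itemize}
\item[(N1)] The width $w(B,B')$ increases with $B$ and $B'$. The family of all curves in $X$ joining $B$ to $B'$ has width at most $w+2$. (Use the Euclidean metric on $[-1,w+1]\times(0,1)$.)
\item[(N2)] If the base and roof of one neck separate those of another on $\Ga$, then the product of the widths is at most $1$. (The leaves of one cross the other from side to side.) If the four arcs have disjoint interiors and the pairs are unlinked, then the necks have disjoint interiors.
\item[(N3)] If $\dist(B,B')\ge\eta$, then $\nu(e)\le\om(|e|,\eta)$ for every arc $e$ in $B$ or in $B'$.
\end{itemize}

\subsection{Finding necks}
For an arc $E$, let $O(E)=w(E,\Ga\sm\inter3E)$.

\begin{lem}\label{snake}
Let $|I|=\de\le\de_*$, let $\Lambda\ge4$ be an integer, and divide $3I$ into arcs $E$ of length $\eta=\de/\Lambda$. Then
$$
W(I;\de)\le\sum_EO(E)+C\Lambda+CK(\eta)/\Lambda .
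$$
\end{lem}

\begin{proof}
Consider the curves joining $I$ to $\Ga\sm\inter3I$. Those having a subarc in $X$ that joins some $E$ to $\Ga\sm\inter 3E$ have width at most $\sum(O(E)+2)$, by (N1). Those having a subarc on the inner side that starts on $3I$ and leaves the $\eta$-neighborhood of its starting point have width at most $C\Lambda$. To see this, use the metric $|d\zeta|/\eta$ on the $\eta$-neighborhood of $3I$ in the collar.

Each remaining curve meets all $\Lambda$ arcs $E$ on one side of $I$. Indeed, if it missed an arc on each side, it would contain a subarc that jumps over one of them with its interior off $\Ga$, and it would be of one of the first two kinds. For every $E$, one of the endpoints of the curve is at distance at least $\eta$ from $E$. So the curve has length at least $\Lambda$ in the metric $\sum_E|\nabla v_{E,\eta}|$. By \eqref{disj}, the area of this metric is at most $C\Lambda K(\eta)$.
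\end{proof}

We call necks {\it disjoint} if their interiors are pairwise disjoint, and so are the interiors of all their bases and roofs.

\begin{lem}\label{disjoint}
Divide $\Ga$ into $q$ closed arcs (``cells''). Suppose that $L\ge q/Q$ of the cells, called marked, have the following property: the neck between the cell and the union of all cells disjoint from it has width at least $K'$. If $K'\ge C_Q$, then there are $L$ disjoint necks of width $K'/8Q$, each having its base in a marked cell $E$ and its roof in a cell disjoint from $E$.
\end{lem}

\begin{proof}
For a marked cell $E$, realize the neck in the hypothesis as $[0,w_E]\times(0,1)$. The cells cut its roof into intervals. By (N1), the one in $E'$ has length at most $w(E,E')$. Choose a maximal $2$-separated set of division points $y+i$ with $1\le y\le w_E-1$, and let $N_E$ be its cardinality. The intervals of length at most $2$ have total length at most $C(N_E+1)$.

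For a chosen point $y+i$, let $D_y$ be the part of the strip $\{1/2<\Im z<3/4\}$ between the geodesics joining $y+i$ to $y-1$ and to $y+1$. The sets $D_y$ are disjoint and have the same positive hyperbolic area. The set $D_y$ lies in the ideal triangle with vertices $0$, $w_E$, $y+i$. Hence it lies in the ideal polygon spanned by the endpoints of all cells, whose area is $\pi(q-2)$. The harmonic measure of $E$ seen from $D_y$ is at least an absolute constant, so a point belongs to such sets for boundedly many $E$. We conclude that $\sum N_E\le Cq$.

Call a pair of disjoint cells {\it heavy} if it contains a marked cell and $w(E,E')>2$. We have shown that the total width of the heavy pairs is at least $(LK'-Cq)/2$. By (N2), heavy pairs are unlinked, so there are at most $q$ of them.

Remove a subneck of width $2$ from each end of each heavy neck. Suppose two heavy pairs share a cell and the two trimmed necks reach the same point $y$ of this cell. Each has a removed piece on either side of $y$. One can then choose a removed piece of each so that the two are linked, contrary to (N2). So the bases and roofs of the trimmed necks have disjoint interiors. By (N2), the trimmed necks of width greater than $1$ are disjoint.

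Cut them into subnecks of width $w=K'/8Q$, discarding the remainders. The width that is left is at least $(LK'-Cq)/2-q(4+w)\ge LK'/8\ge Lw$.
\end{proof}

\subsection{Cutting out a neck}
A curve can escape from a wide neck by passing under its base. We now show that few curves do so, unless $\nu$ is concentrated on short arcs.

Given a neck $R$ and $\de\le\de_*$, let $V(R)$ be the union of $\inter R$ with the two boxes of depth $\de$ in the collar under $\inter B$ and $\inter B'$. It is a domain, and $V(R)\cap\Ga=\inter B\cup\inter B'$. The {\it core} of $R$ is the middle third of $B$ with respect to $\nu$.

\begin{lem}\label{cheap}
Let $R$ be a neck of width $w\ge1$ with $|B|,|B'|\le\de$ and $\dist(B,B')\ge\eta$, where $\eta\le\de$. Let $\eps\le\eta/20$, and assume that $w_0:=\om(\eps,\eta)\le w/600$. Then there is a test function equal to $1$ on the core and to $0$ off $V(R)$ whose energy is at most
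$$
C\big(\de/\eps+K(\eps)\,w_0/w\big).
$$
\end{lem}

\begin{proof}
By (N3), $B$ and $B'$ are longer than $\eps$. Divide them into arcs $e$ of length between $\eps$ and $2\eps$, and let $\hat e$ be the union of $e$ with its neighbors. Then $\nu(\hat e)\le6w_0\le w/100$ and $\sum\nu(\hat e)\le6w$. Consider the sum of three metrics:
\begin{itemize}
\item $|dz|/w$ on $R$, in the strip coordinate;
\item $|d\zeta|/\eps$ on the $\eps$-neighborhood of $B\cup B'$ in the collar;
\item $w^{-1}\sum_e\nu(\hat e)\,|\nabla v_{e,\eps}|$.
\end{itemize}
By \eqref{disj}, its area is at most $C(1/w+\de/\eps+K(\eps)w_0/w)$. It suffices to show that every curve $\gamma$ in $V(R)$ from the core to $\partial V(R)$ has length at least $1/100$.

Suppose that $\gamma$ is shorter. Then each of its excursions to the inner side stays within $\eps/100$ of the point where it left $\Ga$. In particular, $\gamma$ does not reach the bottom of a box. Let $\xi$ be the horizontal coordinate on $\overline R$, extended to the boxes by vertical projection to $\Ga$. Then $\gamma$ ends at a point where $\xi\in\{0,w\}$, so $\xi(\gamma)$ contains an interval of length $w/3$.

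The set $\xi(\gamma\cap X)$ has measure less than $w/100$. The rest of $\xi(\gamma)$ is covered by the sets $\xi(\hat e)$, where $e$ runs over the arcs met by $\gamma$. So $\sum\nu(\hat e)\ge w/4$ over these arcs, and there are at least $25$ of them. Hence, for each of them, $\gamma$ also meets $\Ga$ at distance at least $\eps$ from $e$, and $\int_\gamma|\nabla v_{e,\eps}|\ge1$. The third metric gives $\gamma$ length at least $1/4$, a contradiction.
\end{proof}

\section{The Covering Lemma for invariant curves}\label{covering}

The next estimate combines the two analytic tools of \cite{KL1}. Many translates of a short arc share the hyperbolic area of one window, so a typical translate receives little of it. This small area survives the pullback, because only the local degree matters.

\begin{covlem}
Let $t\le\de_*$ and $\eps\le\de_m\le t/10$. Put $a=1+K(t)\,\de_m/t$. Then
$$
\om(\eps,2t)\le C\Big(a+\sqrt{a\,\om(\eps,\de_m)}\Big).
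$$
\end{covlem}

\begin{proof}
Choose between $c/t$ and $1/t$ arcs $I_k$ of length $t$ at mutual distances at least $4t$. Let $V_k$ be the domains given by Lemma \ref{bump}, and let $S_0=\bigcup V_k$. Let $u_k$ be the harmonic function in the annulus $V_k\sm I_k$ that equals $1$ on $I_k$ and $0$ off $V_k$. Its energy $W_k$ is at most $CK(t)$.

The curve $\{u_k=1/2\}$ has length $\pi W_k$ in the hyperbolic metric of the annulus, and it is shorter in that of $V_k$. In the hyperbolic plane the area of a Jordan domain is at most its perimeter. Hence
\begin{equation}\label{window}
\sum_k\area_{S_0}\{u_k>1/2\}\le CK(t)/t,\qquad\sum_k\EE(u_k)\le CK(t)/t .
\end{equation}

Let $E$ be an arc with $|E|\le\eps$. By (S2), we can find at least $c/\de_m$ translates $E_j=E+j\theta$, with $0\le j\le1/\de_m$, that lie in $\bigcup I_k$ at mutual distances at least $4\de_m$. Apply Lemma \ref{bump} to them, with $\de_m$ in place of $t$. We obtain a second separated family and functions $b_j$ of energy at most $C\om(\eps,\de_m)$. For $E_j\subset I_k$, put
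$$
\beta_j=\min\big(b_j,\max(2u_k-1,0)\big).
$$
The sets $\{\beta_j>0\}$ are disjoint and lie in $\bigcup\{u_k>1/2\}$.

Apply Lemma \ref{transport} to the second family, with $J=\lfloor1/\de_m\rfloor$. By \eqref{window} and averaging, there is a $j$ whose cost is at most $C$ and for which
$$
\area_{S_0}\{\beta_j>0\}\le Ca,\qquad\EE(\beta_j)\le C(a+\om(\eps,\de_m)).
$$
Transporting $\beta_j$ by $j$ steps, we get a function equal to $1$ on $E$ that satisfies the same two bounds in $S_j$, with a larger $C$.

Let $U$ be the component of $S_j$ containing $E$. By Lemma \ref{area}, there is a test function equal to $1$ on $E$ and to $0$ off $U$, with energy at most $C(a+\sqrt{a\,\om(\eps,\de_m)})$. Since $f^j(U)\subset V_k$, all points of $U\cap\Ga$ are at distance less than $2t$ from $E$.
\end{proof}

\section{Improving the widths}\label{improving}

\subsection{Extremal scales}
Let
$$
\Phi=\sup_{\de\le\de_*}\frac{K(\de)}{\log(1/\de)}.
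$$
This number is finite, and Theorem \ref{bounds}(i) asserts that it is bounded independently of $\Ga$.

Call a scale $\de\le\de_*$ {\it $A$-extremal} if $K:=K(\de)\ge\Phi\log(1/\de)/A$. For such a scale $K\ge\Phi/A$, and deeper scales cannot be much worse:
\begin{equation}\label{growth}
K(\de/\la)\le AK(1+\log\la)\qquad(\la\ge1).
\end{equation}
We define the level $p$ by $\de_{p+1}<\de\le\de_p$.

\begin{lem}\label{many}
For each $A$ there is an integer $\Lambda\ge4$ with the following property. Let $\de$ be $A$-extremal, let $\eta=\de/\Lambda$, and let $\Phi\ge C_A$. Then there are at least $c_A/\de_p$ disjoint necks of the same width $w\ge c_AK$, such that
$$
|B|\le\eta,\qquad|B'|\le\de_p,\qquad\dist(B,B')\ge\eta .
$$
Furthermore, if $\de_m\le\eta/20$ and $\la=\de/\de_m$, then
\begin{equation}\label{atoms}
\om(\de_m,\eta)\le C_A\Big(K\la^{-1/3}+\sqrt{K(\de_m)}\Big).
\end{equation}
\end{lem}

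\begin{proof}
Take an arc $I$ of length $\de$ with $W(I;\de)\ge K-2$. By (S1), there are at least $c/\de_p$ translates $I_j=I+j\theta$, $0\le j<q_{p+1}$, at mutual distances at least $5\de$. Apply Lemmas \ref{bump} and \ref{transport} to them with $J=q_{p+1}$. At least half of them have cost at most $C$. For these, $W(I;\de)\le C(W(I_j;\de)+1)$.

By Lemma \ref{snake} and \eqref{growth}, for each such $I_j$,
$$
\sum_{E\subset3I_j}O(E)\ge cK-CAK\,\frac{1+\log\Lambda}{\Lambda}-C\Lambda .
$$
Choose $\Lambda$ so that the middle term is at most $cK/4$. If $K$ is large, we find an arc $E\subset3I_j$ of length $\eta$ with $O(E)\ge c_AK$.

Take these arcs as marked cells, and take the two adjacent arcs of length $\eta$ as their neighboring cells. Divide the rest of $\Ga$ into cells of length at most $\de_p$, using at most $C/\de_p$ cells in all. Lemma \ref{disjoint} gives the necks.

For \eqref{atoms}, apply the Covering Lemma with $t=\eta/2$ and $\eps=\de_m$. By \eqref{growth}, $a\le1+C_AK/\la$ and $K(\de_m)\le AK(1+\log\la)$.
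\end{proof}

\subsection{High type}
We first show that an extremal scale cannot be closely followed by a large partial quotient. Here the Diophantine condition is used.

\begin{lem}\label{high}
For all $A$ and $T\ge1$ there is an $M=M(A,T)$ with the following property. If $\Phi\ge M$, the scale $\de$ is $A$-extremal, $m>p$, and $\de_p/\de_{m-1}\le T$, then $\de/\de_m\le M$.
\end{lem}

\begin{proof}
In this proof the constants may depend on $A$ and $T$. Let $\la=\de/\de_m$. We may assume that $\de_m\le\eta/20$. By (S3), $\log(1/\de_m)\le C\log(1/\de)$. Hence $K(\de_m)\le CK$, and \eqref{atoms} gives
\begin{equation}\label{w0}
w_0:=\om(\de_m,\eta)\le C\big(K\la^{-1/3}+\sqrt K\big).
\end{equation}
Let $q=q_m$ and $g=F^q$. Then $q\le T/\de_p$, and $g$ rotates $\Ga$ by $\pm\de_m$.

\smallskip
{\it Choice of a neck.}
Mark a point in each of the finitely many components of $\hC\sm\Om$. Let $P$ consist of the images under $F^i$, $1\le i\le q$, of the marked points and the critical points of $F$. Then $\#P\le Cq$. So at least half of the necks of Lemma \ref{many} contain at most $C$ points of $P$ in their interior. In each of these, choose a subneck $R$ of width $w'\ge cK$ whose interior misses $P$.

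On $\inter R$, let $G_0$ and $G_1$ be the branches of $g^{-1}$ that extend the inverse rotation along the base and along the roof, respectively. They take values in $X$. Put
$$
e(R)=\sum_{s=0,1}\ \sum_{0\le i<q}\ \int_{F^iG_s(\inter R)}|\nabla\chi|^2 .
$$
For fixed $s$ and $i$, the domains of integration for different necks are disjoint. So we can fix $R$ with $e:=e(R)\le C$.

Let $\psi=\min_{0\le i<q}\chi\circ F^i$. It equals $1$ on $\Ga$, and $g$ is holomorphic where $\psi>0$. The energy of $\psi$ on $G_0(\inter R)\cup G_1(\inter R)$ is at most $e$.

Write $R=[0,w']\times(0,1)$. By (N3), the rotation by $\pm\de_m$ moves a point of the base or roof with $w_0<x<w'-w_0$ to a point of the same arc, and changes $x$ by at most $w_0$. We claim that
\begin{equation}\label{claim}
w'\le C\big(w_0+\log(1/\de_m)\big).
\end{equation}

\smallskip
{\it Case 1: $G_0\ne G_1$.}
Then the images of these branches are disjoint. Consider a leaf of $R$ with $w_0+1<x<w'-w_0-1$. It starts in $G_0(\inter R)$; take its maximal initial subarc in this domain. The image of this subarc under $g$ starts on the base of $R$, at distance at least $1$ from the sides, and ends on $\partial R$.

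This image cannot end in the open base. Indeed, the subarc would then end on $\Ga$ within $\de_m$ of the base, whereas the leaf returns to $\Ga$ only on the roof. So the image has Euclidean length at least $1$. In the same way, the leaf has a terminal subarc in $G_1(\inter R)$ whose image has length at least $1$.

The leaves for which $\psi$ vanishes somewhere on these two subarcs have width at most $e$. For the others, use the metric $g^*|dz|$ on the part of the two domains where $\psi>0$. Its area is at most $2w'$, and the leaves have length at least $2$. Therefore
$$
w'-2w_0-2\le e+w'/2,
$$
which gives \eqref{claim}.

\smallskip
{\it Case 2: $G_0=G_1=:G$.}
Let $Y$ be the set of $z\in\inter R$ such that $F^iG(z)\notin\Om$ for some $0\le i<q$. The branch $G$ is holomorphic off $Y$. The function $\psi\circ G$ has energy at most $e$, equals $1$ on the base, and vanishes on $Y$. So the leaves meeting $Y$ have width at most $e$.

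Take $z\in Y$, and join $F^iG(z)$ to a marked point by a path in $\hC\sm\Om$. By the choice of $P$, the marked point is not in $F^iG(\inter R)$. So an initial part of the path pulls back to a path in $Y$ that tends to $\partial R$. It cannot accumulate on the open base or roof, since $F^iG$ maps both into $\Ga$. Hence it approaches a side, and $z$ is within $e$ of that side.

Let $R'$ be obtained from $R$ by removing width $e+w_0+1$ at each end. We may assume that its width $\ell$ is at least $3$. The map $G$ is holomorphic in $R'$, takes values in the strip $X$, and sends the base and roof of $R'$ into those of $R$. So $\Im G(z)-\Im z$ is harmonic in $R'$, is bounded by $1$, and vanishes on the horizontal sides. Expanding it in a sine series, we see that $|G'-1|\le C\exp(-\pi\ell/2)$ on the closed middle unit square.

On the horizontal sides, $G(z)-z$ is real. It has opposite signs on the base and on the roof, because $G$ acts on both as the same rotation of $\Ga$. Hence $|G(x)-x|\le C\exp(-\pi\ell/2)$ on the middle unit interval of the base. On the other hand, an orbit of $G$ crosses this interval in at most $1+1/\de_m$ steps. Thus $\ell\le C\log(1/\de_m)$, and \eqref{claim} follows.

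\smallskip
From \eqref{w0} and \eqref{claim} we get
$$
cK\le C\big(K\la^{-1/3}+\sqrt K+\log(1/\de)\big).
$$
Recall that $K\ge\Phi/A$ and $\log(1/\de)\le AK/\Phi$. If $\Phi$ is large, the last two terms contribute less than $cK/2$, and so $\la$ is bounded.
\end{proof}

\subsection{Bounded type}
We can now prove the first a priori bound.

\begin{proof}[Proof of Theorem \ref{bounds}(i)]
We assume that $\Phi$ exceeds finitely many constants that appear below, and derive a bound on $\Phi$.

Take a $2$-extremal scale $\de$. By Lemma \ref{high} with $T=1$, we have $\de/\de_{p+1}\le M(2,1)$. By \eqref{subdiv}, the scale $\de_{p+1}$ is then $A$-extremal for some fixed $A$. So we may assume that $\de=\de_p$ is $A$-extremal. From now on the constants may depend on $A$.

For $T>1$, apply Lemma \ref{high} to the first level $m$ with $\de/\de_m\ge T$. We obtain:
\begin{equation}\label{avail}
\text{if $\Phi\ge M(A,T)$, then there is an $m$ with }\ T\le\de/\de_m\le M(A,T).
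\end{equation}

Consider the necks of Lemma \ref{many}. There are at least $c/\de$ of them, of width $w\ge cK$. By \eqref{atoms}, \eqref{growth} and \eqref{avail}, for large $\Phi$ there is a level $l$ such that
$$
\de_l\le\eta/20,\qquad\de/\de_l\le C,\qquad\om(\de_l,\eta)\le w/1200 .
$$
Cut each neck into two halves $R_1$, $R_2$ of width $w/2$. By (N3), their cores are longer than $3\de_l$. The domains $V(R_s)$ of all the halves, with base points in the cores, form a separated family. Apply Lemma \ref{transport} with $J=\lfloor1/\de_l\rfloor\le C/\de$, and fix a neck both of whose halves have cost at most $C$.

Let $m\ge l$ be a level to be chosen, and let $\la=\de/\de_m$. By Lemma \ref{cheap} with $\eps=\de_m$, together with \eqref{atoms} and \eqref{growth}, there are test functions $u_1$, $u_2$ such that $u_s=1$ on the core of $R_s$, $u_s=0$ off $V(R_s)$, and
$$
\EE(u_s)\le Z:=C\Big(\la+K\la^{-1/3}(1+\log\la)+\sqrt K\,(1+\log\la)^{3/2}\Big).
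$$

Let $E$ be any arc of length $\de_l$, and let $x\in E$. By (S2), $E$ can be moved into either core in at most $J$ steps. Transporting $u_1$ and $u_2$, we obtain test functions $\tilde u_1$, $\tilde u_2$ of energy at most $CZ$ that equal $1$ on $E$. Let $B_s$ and $B_s'$ be the base and roof of $R_s$. If $y\in\Ga$ and $\tilde u_s(y)>0$, then either $\dist(x,y)\le\eta$, or
$$
y-x\in D_s:=\{b'-b:\ b\in\inter B_s,\ b'\in\inter B'_s\}.
$$

The sets $D_1$ and $D_2$ are disjoint. Indeed, up to relabeling the halves, the four arcs lift to an interval of length less than $1$ in the order $B_1$, $B_2$, $B_2'$, $B_1'$. So both sets lie in $(0,1)$, and every element of $D_1$ exceeds every element of $D_2$.

It follows that $\min(\tilde u_1,\tilde u_2)$ vanishes on $\Ga$ at distance greater than $\eta$ from $x$. Hence $\om(\de_l,\de)\le CZ$, and by \eqref{subdiv},
$$
K\le C_1\Big(\la+K\la^{-1/3}(1+\log\la)+\sqrt K\,(1+\log\la)^{3/2}\Big),
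$$
where $C_1$ does not depend on $m$. Choose $T\ge\de/\de_l$, bounded by a constant, so that $C_1\la^{-1/3}(1+\log\la)\le1/2$ for all $\la\ge T$. Then choose $m$ by \eqref{avail}. Now $\la$ is bounded, and the last inequality bounds $K$. Since $\Phi\le AK$, the proof is complete.
\end{proof}

\subsection{Conclusion}\label{conclusion}
The square root in the Covering Lemma turns the logarithmic bound into a uniform one.

\begin{proof}[Proof of Theorem \ref{bounds}(ii)]
Let $t_0=t/2\le\de_*$. Given $t_k$, let $m$ be the first level with $\de_m\le t_k/(10\log(1/t_k))$, and put $t_{k+1}=\de_m/2$. By (S3), $\log(1/t_{k+1})\le C\log(1/t_k)$.

By part (i), the Covering Lemma applies to $t_k$ and $\de_m$ with $a\le C$. It gives
$$
\om(\eps,2t_k)\le C_0\,\om(\eps,2t_{k+1})^{1/2}\qquad\text{for }\eps\le2t_{k+1}.
$$
Take $\eps=2t_N$ and iterate. Using (i) once more, we obtain
$$
\om(2t_N,t)\le C_0^2\,K(2t_N)^{2^{-N}}\le C_0^2\,\big(C^{N+1}\log(1/t_0)\big)^{2^{-N}}.
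$$
For large $N$ the right-hand side is at most $2C_0^2$. Neither $N$ nor $t_N$ depends on $\Ga$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\Sigma$ be the component of $\partial\Delta$ at the chosen end. We use the spherical metric and the following classical facts; see \cite{A,P}.
\begin{itemize}
\item The points of $\Sigma$ accessible from $\Delta$ are dense in $\Sigma$. A path in $\Delta$ landing at such a point pulls back by $h$ to a path landing at some angle in $\T$, and different points give different angles.
\item The map $h$ has radial limits at almost every angle.
\item If two disjoint continua have diameters bounded below and their distance tends to $0$, then the width of the family of curves joining them tends to $\infty$.
\end{itemize}
Fix three accessible points. A sufficiently short arc of $\T$ stays away from the angles of at least two of them. So its complement in $\Ga$ has diameter at least $c$, for all $\Ga$ close to $\Sigma$.

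\smallskip
{\it Continuity.}
Suppose that there are arcs $E_n\subset\Ga_n$, with $|E_n|\to0$ and $\Ga_n$ tending to $\Sigma$, whose spherical diameters are bounded below. Passing to a subsequence, assume that their angles converge to $x\in\T$ and that some points of $E_n$ converge to $z\in\Sigma$.

Given $\sigma>0$, choose an accessible point within $\sigma$ of $z$ whose angle $x'$ is different from $x$. Let $t<\dist(x,x')/2$ be small. The path landing at this point crosses $\Ga_n$ at angles tending to $x'$. So for large $n$, the two continua in the definition of $W(E_n;t)$ are within $2\sigma$ of each other. For small $\sigma$ this contradicts Theorem \ref{bounds}(ii).

Thus the maps $x\mapsto h(x+iy)$ are equicontinuous as $y\to0$. Since they converge on a dense set of angles, they converge uniformly, and $h$ extends continuously to $\T$.

\smallskip
{\it Injectivity.}
Suppose that $h(x)=h(x')$ with $x\ne x'$. Take a small $t<\dist(x,x')/2$ and an arc $E$ centered at $x$ that is short enough for Theorem \ref{bounds}(ii). By the Reflection Principle, $h$ is not constant on $E$. So as $y\to0$, the two continua in the definition of $W(E;t)$ have diameters bounded below, while their distance tends to $0$. This again contradicts Theorem \ref{bounds}(ii). Hence $\Sigma$ is a Jordan curve, and $f|\Sigma$ is conjugate to the rotation by $\theta$.

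\smallskip
{\it The critical point.}
The last step is the argument of Ghys \cite{G}. Suppose that $\Sigma$ contains no critical point. Then $f$ is injective near $\Sigma$ and preserves its two sides. Conjugate $f$ by the Riemann map of the side that does not contain $\Delta$. By reflection, we obtain an analytic circle diffeomorphism with rotation number $\pm\theta$.

By the Herman--Yoccoz Theorem \cite{Y}, an analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to a rotation. So $\Sigma$ has an invariant annular collar on that side, which $f$ maps bijectively onto itself. The union of $\Delta$, $\Sigma$ and this collar is a larger rotation domain, so $\Delta$ is not maximal.
\end{proof}

\section{Appendix: Hyperbolic area and extremal width}

\subsection{Area gained in one pullback}

\begin{lem}\label{gain}
Let $S$ be an open set missing $\Ga_*$, and let $S'=\Om\cap f^{-1}(S)$. Then the measure $\gamma=\rho_{S'}^2-f^*\rho_S^2$ on $S'$ is nonnegative, and $\gamma(S'\cap\supp\chi)\le C$, where $C$ does not depend on $S$.
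\end{lem}

\begin{proof}
Let $\phi=\log(\rho_{S'}/f^*\rho_S)$ on $S'$, and $\phi=0$ on $\Om\sm S'$. By the Schwarz Lemma, $\phi\ge0$ and $\gamma\ge0$. Away from the critical points, the Laplacian of $\phi$ in $S'$ is $\gamma$.

Let $z\in S'$ be non-critical. Let $r(z)$ be the radius of a spherical disk about $f(z)$ on which the inverse branch through $z$ is defined and takes values in $\Om$. We can choose $r(z)$ bounded below on compact subsets of $\Om$ free of critical points, and $r(z)\ge c|z-z_0|^k$ near a critical point $z_0$ of local degree $k$. If the hyperbolic ball of radius $s$ about $f(z)$ in $S$ lies in this disk, then the Schwarz Lemma gives
$$
\phi(z)\le\log\coth(s/2).
$$
Since $S$ misses $\Ga_*$, the metric $\rho_S$ is at least $c$ times the spherical one. So we can take $s=c\,r(z)$. If $z$ tends to a non-critical point $z_1\in\Om\cap\partial S'$, then we can let $s\to\infty$, because $\rho_S$ dominates the complete metric of $\hC\sm(\Ga_*\cup\{f(z_1)\})$.

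Hence $\phi$ is continuous and subharmonic off the critical points, and it is bounded on compact subsets there, uniformly in $S$. Near a critical point, $\phi\le k\log(1/|z-z_0|)+C$. So the distributional Laplacian of $\phi$ is a measure $\mu\ge\gamma$ minus point masses $2\pi k$ at the finitely many critical points in $\Om$.

Fix a smooth function $\tilde\chi\ge0$ with compact support in $\Om$ that equals $1$ near $\supp\chi$ and near these critical points. Then
$$
\gamma(S'\cap\supp\chi)\le\int\tilde\chi\,d\mu=\int\phi\,\nabla^2\tilde\chi+2\pi\sum k\le C.\qedhere
$$
\end{proof}

\subsection{From area to width}

\begin{lem}\label{area}
Let $U\subset\hC$ be a hyperbolic domain, and let $E\subset U$ be a continuum. Let $\beta$ be a test function equal to $1$ on $E$, with $\area_U(U\cap\{\beta>0\})\le a$ and $\EE(\beta)\le Z$. Then there is a test function with compact support in $U$, equal to $1$ on $E$, whose energy is at most $C(1+a+\sqrt{aZ})$. The constant $C$ is absolute.
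\end{lem}

\begin{proof}
All distances are hyperbolic. Let $r=1/4$, and let $N$ be the $r$-neighborhood of $E$. The function $\max(1-\dist(\cdot,E)/r,0)$ has energy at most $16\area N$, so it suffices to bound this area. We may assume that $E$ is not contained in a ball of radius $r$.

Let $D$ be a ball of radius $r$ centered at a point of $E$ where the injectivity radius satisfies $\inj\ge r$. Every concentric circle in $D$ meets $E$. On almost every such circle, either $\beta>0$ everywhere, or $\int|\nabla\beta|\ge1$. Integrating over the radius, we get
$$
\int_{D\cap\{\beta>0\}}(1+|\nabla\beta|)\ge c .
$$
By the Cauchy--Schwarz Inequality, any family of disjoint balls of this kind has at most $n=C(a+\sqrt{aZ})$ members. Therefore the $r$-neighborhood of $E\cap\{\inj\ge r\}$ is covered by at most $n$ balls of radius $3r$.

The rest of $N$ lies in those components of $\{\inj<2r\}$ that meet $E\cap\{\inj<r\}$. By the Collar Theorem \cite{B}, each component lies in a standard collar or cusp, and so has area at most $4$. If there are at least two such components, then each contains a point of $E$ with $\inj=r$, together with the ball of radius $r$ about it. So there are at most $n+1$ of them, and $\area N\le C(n+1)$.
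\end{proof}

\end{document}
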